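# Minimax Estimation of Every $f$-Divergence between Discrete Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax risk of estimating an arbitrary $f$-divergence between unknown distributions on $k$ symbols. With $n$ samples from each of two distributions, the risk is given, within universal constants, by the polynomial approximation errors and the modulus of continuity of one univariate function. For unequal sample sizes and any fixed number of distributions, the risk equals the value of a band-limited approximation problem up to a factor $1+o(1)$ and a two-point term, uniformly in $f$. This gives exact asymptotic constants for the total variation, Hellinger and Jensen–Shannon divergences. For $n\le k^2/\log^2k$, one estimated pair of distributions is rate-optimal for all $f$ at once.

## 1. Introduction

For a convex function $f$, the $f$-divergence between distributions $P,Q$ on $[k]$ is
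$$D_f(P\|Q)=\sum_{i=1}^k q_i f(p_i/q_i).$$
This family [Csi67] contains the total variation, Hellinger, Jensen–Shannon and Kullback–Leibler (KL) divergences. Up to a sign and an additive constant, it also contains the Bayes risk of every decision problem with two hypotheses.

We consider estimating $D_f(P\|Q)$ from $m$ samples of $P$ and $n$ samples of $Q$. Han, Jiao and Weissman [HJW16], and several related works, studied the minimax rate one divergence at a time, each with its own approximation argument. These works leave three questions open.

1. **The rate for arbitrary $f$.** In the known cases, optimal estimators enlarge the effective sample size by a logarithmic factor. Does this happen for every $f$, and which property of $f$ determines the rate?
2. **The exact risk.** The known upper and lower bounds differ by unspecified constants. What is the risk to first order?
3. **One estimator for all $f$.** Can a pair $(\widehat P,\widehat Q)$, chosen without knowing $f$, attain the minimax rate of each $f$?

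We answer these questions below.

### 1.1 Notations

Put $L=\log k$. The constants in $\lesssim,\asymp,O(\cdot)$ and the constants $C$ depend only on the number $r$ of distributions, unless a subscript says otherwise. We write $\Delta_wF(z)=F(z+w)-F(z)$. A function on $\mathbb R^r$ is *even* if it is even in each coordinate.

Let $\mathcal B_b$ be the set of continuous functions $F=O(1+|z|^2)$ whose Fourier transform is supported in $\{|\xi|\le b\}$. For continuous $g$ on $[0,1]$, let $E_d(g)$ be its uniform distance to the polynomials of degree at most $d$, and put
$$\omega(g,t)=\sup_{|\theta-\theta'|\le t}|g(\cos^2\theta)-g(\cos^2\theta')|.$$
The minimax risk is $R=\inf_{\widehat D}\sup\mathbb E|\widehat D-D|$, where the supremum is over all distributions on $[k]$.

### 1.2 Main Results

If $f(0+)$ or $\lim_{t\to\infty}f(t)/t$ is infinite, then $R=\infty$; Theorem 4 treats such $f$ under a likelihood ratio bound. Otherwise $g(x)=(1-x)f(x/(1-x))$ is continuous on $[0,1]$, and
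$$D_f(P\|Q)=D_g(P,Q):=\sum_i(p_i+q_i)\,g\Big(\frac{p_i}{p_i+q_i}\Big).$$
Subtracting an affine function from $g$ changes $D_g$ by a known constant, so we normalize $g(0)=g(1)=0$. Define
$$K=\max\Big\{1,\sqrt{\frac{n\log k}{k}}\Big\},\qquad N(g)=\max_{1\le d\le K}\Big(\frac dK\Big)^2E_d(g),\qquad \varrho(g)=N(g)+\omega(g,n^{-1/2}).$$

**Theorem 1.** For every continuous $g$, every $k\ge3$ and every $m=n\ge1$, we have $R\asymp\varrho(g)$, with universal constants.

The following consequences are immediate.

**Corollary 1.** Fix a non-affine $f$ for which $D_f$ is bounded. As $k\to\infty$, consistent estimation is possible if and only if $n\gg k/\log k$. The risk is always $\gtrsim_f K^{-2}$. If $E_d(g)\asymp_f d^{-\gamma}$, then $N(g)\asymp_f K^{-\min(\gamma,2)}$.

For example, for $\gamma\ge1$ and $n\ge k/\log k$, the divergence $\sum_i|p_i-q_i|^\gamma(p_i+q_i)^{1-\gamma}$ has rate $(k/(n\log k))^{\min(\gamma,2)/2}+n^{-1/2}$. The Jensen–Shannon divergence has rate $k/(n\log k)+n^{-1/2}$.

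Theorem 1 comes from a sharper and more general result. Let $\varphi:[0,\infty)^r\to\mathbb R$ be continuous and homogeneous of degree one, with $r\ge2$. We observe $n_l$ samples from $P_l$ and estimate
$$D=\sum_i\varphi(P_1(i),\dots,P_r(i)).$$
This covers $f$-divergences, their multi-distribution versions [DKR18], multi-class Bayes risks, and mutual information with a known $r$-ary input distribution. Convexity is not needed. After subtracting a linear function, we assume that $\varphi$ vanishes on the coordinate axes.

We use square-root coordinates $z\in\mathbb R^r$:
$$s_l(z)=z_l^2/n_l,\qquad s=\textstyle\sum_l s_l,\qquad \Phi(z)=\varphi(s_1(z),\dots,s_r(z)).$$
The function $\Phi$ is even and homogeneous of degree two. An error $e(z)$ per symbol produces a total bias of at most
$$\|e\|_*=\inf\Big\{a_0+\dots+a_r:\ a_0,\dots,a_r\ge0,\ \ |e|\le \frac{a_0}k+\sum_{l=1}^r a_ls_l\text{ on }\mathbb R^r\Big\}.$$
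Define
$$A(b)=\inf_{G\in\mathcal B_b}\|\Phi-G\|_*,\qquad A=A(2\sqrt{\log k}),$$
$$\Omega=\sup_{z,\ |w|\le L^{-1/2}}\frac{|\Delta_w^3\Phi(z)|}{k^{-1}+s(z)},\qquad V=\sup_{s(z)\le1,\ |w|\le1}|\Delta_w\Phi(z)|.$$
By homogeneity, $A$ and $\Omega$ depend on the sample sizes only through the products $n_l\log k$. The quantity $V$ is a two-point modulus.

**Theorem 2.** Let $k\ge r+1$ and $n_*:=\min_l n_l\ge k/\log k$. For every $\delta>0$ there is $C_\delta$, depending only on $\delta$ and $r$, such that for every $\varphi$,
$$|R-A|\le\delta A+C_\delta V.$$
Moreover $R\gtrsim V$ and $A\asymp\Omega$, so $R\asymp\Omega+V$. This rate is attained by an estimator that is linear in $\varphi$.

Thus $R=(1+o(1))A$ whenever $V=o(A)$. Let $\beta_*=0.28016\ldots$ be Bernstein's constant, the uniform distance on $\mathbb R$ from $|u|$ to the entire functions of exponential type at most one [Ber38, VC85].

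**Corollary 2.** Let $k\to\infty$.

(a) For both $\frac12\sum_i|p_i-q_i|$ and $1-\sum_i\sqrt{p_iq_i}$, and all $m,n\gg k/\log k$,
$$R=(1+o(1))\,\frac{\beta_*}2\sqrt{\frac k{\log k}\Big(\frac1m+\frac1n\Big)}.$$

(b) Fix a non-affine $f$ with $\sup_d d^2E_d(g)<\infty$, such as that of the Jensen–Shannon divergence. If $k/\log k\ll m=n\ll k^2/\log^2k$, then $R=(1+o(1))\,C_f\,k/(n\log k)$, where
$$C_f=\inf_{F\in\mathcal B_2}\sup_{y\in\mathbb R^2}|y_2^2f(y_1^2/y_2^2)-F(y)|\in(0,\infty).$$

The next theorem covers the range in which the first term of $\varrho$ dominates for every $f$.

**Theorem 3.** Let $k\ge3$ and $k/\log k\le m=n\le k^2/\log^2k$. There is an estimated pair $(\widehat P,\widehat Q)$, not depending on $g$, such that for all $P,Q$,
$$\mathbb E\sup_{g\ne0}\frac{|D_g(\widehat P,\widehat Q)-D_g(P,Q)|}{\varrho(g)}\lesssim1.$$

Finally, let $R_U$ be the minimax risk over the class of [HJW16], in which $p_i\le Uq_i$ for all $i$. For $f$ continuous on $[0,\infty)$, let $g_U$ be the function $x\mapsto g(Ux/(U+1))$, normalized to vanish at $0$ and $1$.

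**Theorem 4.** If $k\ge3$, $m=n\ge k/\log k$ and $2\le U\le n$, then $\varrho(g_U)\lesssim R_U\lesssim\varrho(g_{2U})$.

For the KL divergence with $n\ge kU/\log k$, both sides are of order $kU/(n\log k)+\sqrt{U/n}$. For equal sample sizes, this removes the conditions $U\gtrsim\log^2k$ and $\log k\gtrsim\log n$ of [HJW16].

We do not treat unequal sample sizes below $k/\log k$, or unequal sample sizes under a likelihood ratio bound. Our estimators use $k$, and we make no claim about running time.

### 1.3 Related Work

Valiant and Valiant [VV11] discovered the $k/\log k$ sample complexity for entropy and total variation. Minimax rates by polynomial approximation were obtained for entropy in [JVHW15, WY16], for KL divergence in [HJW16, BZLV18], and for total variation in [JHW18]. The last of these assumes $\log n\lesssim\log k$ and raises the question whether that restriction is tight. Corollary 2(a) shows that it can be dropped when the rate is written with $\log k$. Earlier versions of [HJW16] also treat the Hellinger distance. We know of no previous characterization for general $f$, and no previous exact constant for a divergence between two unknown distributions on a large alphabet.

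For a single distribution, Fukuchi and Sakuma [FS18] give rates when the summand has a power-type singularity at zero, and Hao and Orlitsky [HO19] give general upper bounds. Polyanskiy and Wu [PW19] relate risks of separable functionals to convex programs. Plug-in estimators that do not depend on the functional come from moment matching [VV11, LMM18] and profile maximum likelihood [ADOS17]. Theorem 3 uses moment matching too, but it compares each $f$ with its own minimax risk.

Several ingredients of our proofs are borrowed. The duality between approximation and indistinguishable priors is from [LNS99, CL11, WY16]. Cai and Low [CL11] also found Bernstein's constant in a Gaussian problem with bounded means. Inverting the heat operator to obtain unbiased estimators is classical, and Zhou and Li [ZL19] combine it with a frequency cutoff in the Gaussian model. We also use the standard representation of the noncentral $\chi^2$ law as a Poisson mixture.

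Our argument rests on two further observations. First, a single Fourier bound for the Poisson likelihood (Lemma 3) gives the same cutoff $2\sqrt{\log k}$ for estimators and for priors. Second, homogeneity makes $A(b)$ stable under small changes of $b$, so the bounds meet without regularity assumptions on $f$.

### 1.4 Organization

Section 2 constructs the estimators, and Section 3 analyzes them. Appendix A states the auxiliary lemmas. Appendix B proves the lower bounds in Theorem 2. Appendix C derives Theorems 1 and 4 and Corollary 2. Appendix D proves the auxiliary lemmas.

## 2. Estimator Construction

We work under the assumptions of Theorem 2. They imply
$$s(w)\le |w|^2/n_*\le L|w|^2/k.\tag{1}$$

### 2.1 Construction for band-limited functions

Write $X\sim\pi(z)$ when the coordinates $X_l\sim\mathsf{Poi}(z_l^2)$ are independent. The likelihood is
$$\pi_x(z)=\prod_l e^{-z_l^2}z_l^{2x_l}/x_l!.$$
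For even $F\in\mathcal B_b$, obtain $F^\sharp$ by multiplying the Fourier transform of $F$ by $e^{|\xi|^2/4}$. Define
$$\widehat F(x)=c_x\int_{\mathbb R^r}F^\sharp(w)\pi_x(w)\,dw,\qquad c_x=\prod_l\frac{x_l!}{\Gamma(x_l+1/2)}.\tag{2}$$
Lemma 4 shows that $\widehat F(X)$ is unbiased for $F(z)$, with variance inflated by about $e^{b^2/4}$. Averaging over $k$ symbols absorbs this factor up to $b=2\sqrt{\log k}$.

Fix a radial Schwartz kernel $\kappa$ whose Fourier transform equals one on $|\xi|\le3/4$ and vanishes for $|\xi|\ge1$. Let $J_b$ be convolution with $b^r\kappa(b\,\cdot)$. Then $J_b\Phi\in\mathcal B_b$, and $J_b$ is the identity on $\mathcal B_{b/2}$. For $t\ge1$, write $G^t(z)=t^2G(z/t)$.

### 2.2 Construction for general divergences

Fix $\delta\in(0,1/2]$, a bandwidth $b\in[\sqrt L/2,2\sqrt L]$, and an even $G\in\mathcal B_b$. Put $\lambda=k^{-1+\delta/2}$ and $t=k^{\delta/8}$.

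1. Draw independent $n_l'\sim\mathsf{Poi}((1-\delta^2)n_l)$. If some $n'_l>n_l$, output the empirical plug-in estimator.
2. Otherwise use $n_l'$ observations from $P_l$ and split them at random. This gives counts $X_i\sim\pi(z_i)$ and $X_i'\sim\pi(\sqrt\delta z_i)$, where $z_{il}^2=(1-\delta)n_lP_l(i)$.
3. Call symbol $i$ *light* if $\sum_lX'_{il}/(\delta n_l)\le\lambda$, and *heavy* otherwise.
4. Output $\widehat T/(1-\delta)$, where
$$\widehat T=\sum_{i\text{ light}}\widehat G(X_i)+\sum_{i\text{ heavy}}\widehat{G^t}(X_i).$$

A few remarks are in order.

- Heavy symbols are too few to average out a large variance. By homogeneity, $G^t$ approximates $\Phi$ on these symbols essentially as well as $G$, with a much smaller bandwidth.
- Choosing $G$ nearly optimal in $A(b)$ gives the exact constant. Choosing $G=J_b\Phi$ makes the estimator linear in $\varphi$.
- Averaging over the auxiliary randomness gives a deterministic estimator with no larger risk.

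### 2.3 Construction of the common plug-in pair

Let $r=2$ and $m=n$. Let $\widehat D(g)$ be the estimator above with $\delta=1/10$, $b=\sqrt L/2$ and $G=J_b\Phi$. Extend it linearly to unnormalized $g$ using the known value of $D_g$ for affine $g$.

Let $2^{j_*}\le K<2^{j_*+1}$, and let $\mathcal G$ be the set of polynomials of degree at most $2^{j_*}$ with $N(g)\le1$. Define $(\widehat P,\widehat Q)$ as a minimizer, over pairs of distributions on $[k]$, of
$$\sup_{g\in\mathcal G}|D_g(\widehat P,\widehat Q)-\widehat D(g)|.\tag{3}$$

## 3. Estimator Analysis

We analyze $\widehat T$ as if infinite samples were available, so that all counts are independent and Poisson. Step 1 is accounted for in Section 3.3.

**Proposition 1.** Suppose $\|\Phi-G\|_*<a$ and $k\ge k_\delta$. Then
$$|\mathbb E\widehat T-(1-\delta)D|\le(1+rk^{-\delta/4})a,\qquad \mathsf{Var}\,\widehat T\lesssim V^2+a^2\big(\lambda e^{b^2/4+Cb}+Lk^{-\delta/4}\big).$$
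The term $Lk^{-\delta/4}$ may be omitted when $G=J_b\Phi$.

### 3.1 Bias analysis

Write $\mu_i=s(z_i)$, so that $\sum_i\mu_i\le r$. Let $\alpha_i$ be the probability that $i$ is light. The statistic in Step 3 has mean $\mu_i$ and variance at most $\mu_i/(\delta n_*)$. The Markov and Chebyshev inequalities give
$$1-\alpha_i\le\mu_i/\lambda,\qquad \alpha_i\mu_i\le\max\{2\lambda,4/(\delta n_*)\}=2\lambda.\tag{4}$$

Choose $a_0,\dots,a_r$ with sum at most $a$ and $|\Phi-G|\le a_0/k+\sum_la_ls_l$. By homogeneity, $G^t$ satisfies the same bound with $a_0t^2$ in place of $a_0$. Since $\sum_i\Phi(z_i)=(1-\delta)D$, Lemma 4 bounds the bias by
$$a+\frac{at^2}k\sum_i(1-\alpha_i)\le a(1+rk^{-\delta/4}).$$

### 3.2 Variance analysis

The variance of the $i$-th summand is
$$\alpha_i\mathsf{Var}\,\widehat G+(1-\alpha_i)\mathsf{Var}\,\widehat{G^t}+\alpha_i(1-\alpha_i)(G-G^t)^2(z_i).$$
The last terms sum to $\lesssim a^2\sum_i\alpha_i(t^2/k+\mu_i)^2\lesssim a^2\lambda$, by (4) and $t^4/k=\lambda$.

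For the first terms, put $F=J_1\Phi$ and note that $A\le a$. By Lemma 2 and (1),
$$|G-F|(z_i+w)\lesssim a(L/k+\mu_i)(1+|w|)^2.$$
Apply Lemma 4 to $G-F$ and Lemma 5 to $F$. With (4), this gives
$$\sum_i\alpha_i\mathsf{Var}\,\widehat G(X_i)\lesssim V^2+a^2\lambda e^{b^2/4+Cb}.$$

For the middle terms, put $\beta=2b/t\le1$. Then
$$G^t=J_\beta\Phi+J_\beta(G^t-\Phi),\qquad 1/(\beta^2n_*)\lesssim t^2/k.$$
Lemma 1 controls the oscillation of the first function. Differentiating the kernel shows that the second has gradient $\lesssim\beta a(t^2/k+s)$. Lemma 4, with bandwidth one, yields
$$\mathsf{Var}\,\widehat{G^t}(X_i)\lesssim V^2(\mu_i+t^2/k)+\beta^2a^2(\mu_i+t^2/k)^2.$$
Multiplying by $1-\alpha_i$ and summing gives $\lesssim V^2+a^2Lk^{-\delta/4}$. If $G=J_b\Phi$, then $G^t=J_{b/t}\Phi$, and Lemma 1 alone applies. This proves Proposition 1. ∎

### 3.3 Upper bound in Theorem 2

The exceptional event in Step 1 is independent of the data and has probability at most $re^{-c_\delta n_*}$, for some $c_\delta>0$. The empirical plug-in estimator has risk $\lesssim kV$ by Lemma 1. Since $n_*\ge k/L$, this event contributes $O_\delta(V)$.

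Take $b=2(1-\delta)\sqrt L$, and let $a$ decrease to $A(b)\le(1-\delta)^{-2}A$. The approximant $G$ can be made even by averaging over reflections. Since $\lambda e^{b^2/4}=k^{-3\delta/2+\delta^2}$, Proposition 1 gives
$$R\le(1+C\delta)A+C_\delta V\qquad(k\ge k_\delta).\tag{5}$$
For $k<k_\delta$, Lemmas 1 and 2 show that both $R$ and $A$ are $O_\delta(V)$, so the first assertion of Theorem 2 is automatic.

For the linear estimator of Section 2.3, which is defined in the same way for any $r$ and $n_l$, Lemma 2 allows $a\asymp A$. For $k$ above a constant, we obtain
$$|\mathbb E\widehat T-(1-\delta)D|\lesssim A,\qquad \sqrt{\mathsf{Var}\,\widehat T}\lesssim V+k^{-1/3}A.\tag{6}$$
For bounded $k$, the empirical plug-in estimator is linear and suffices.

### 3.4 Proof of Theorem 3

We may assume $k$ is large, since otherwise $K$ is bounded and any pair works. In the stated range, $K^2\le\min(\sqrt n,k)$. Appendix C.1 shows that $A\asymp N(g)$ and $V\asymp\omega(g,n^{-1/2})$.

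Let $\Xi=\sup_{g\in\mathcal G}|\widehat D(g)-D_g(P,Q)|$. We show that $\mathbb E\Xi\lesssim1$. By (6), the bias is $O(1)$ uniformly on $\mathcal G$. The exceptional event contributes at most $CK^2e^{-cn}\lesssim1$.

Let $\xi_l$ be the centered value of $\widehat T$ at the Chebyshev polynomial $T_l(2x-1)$. This polynomial has $N\lesssim l^2/K^2$ and $\omega(\cdot,n^{-1/2})\lesssim l/\sqrt n$. Hence (6) gives
$$\|\xi_l\|_2\lesssim k^{-1/3}l^2/K^2+l/\sqrt n.$$
Decompose $g\in\mathcal G$ as in (8). The Chebyshev coefficients of $g_j$ have Euclidean norm $\lesssim K^24^{-j}$. By Cauchy–Schwarz, the expected supremum of the centered part is
$$\lesssim\sum_{j\le j_*}K^24^{-j}\,2^{j/2}\Big(k^{-1/3}\frac{4^j}{K^2}+\frac{2^j}{\sqrt n}\Big)\lesssim k^{-1/3}\sqrt K+\frac{K^2}{\sqrt n}\lesssim1.$$

The true pair competes in (3), so $|D_g(\widehat P,\widehat Q)-D_g(P,Q)|\le2\Xi$ on $\mathcal G$. Any continuous $g$ is within $4N(g)$ of its best approximant of degree $2^{j_*}$, and that approximant has $N\lesssim N(g)$. The error for $g$ is therefore $\lesssim(1+\Xi)N(g)$. ∎

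## Appendix A. Auxiliary Lemmas

**Lemma 1.**

(a) With $\tau^2=s(z)+s(w)$,
$$|\Delta_w\Phi(z)|\lesssim V(\tau^2+\tau|w|).\tag{7}$$

(b) For $0<\beta\le1$ and $\tau^2=s(z)+1/(\beta^2n_*)$, we have $|\Delta_wJ_\beta\Phi(z)|\lesssim V(\tau^2+\tau)(1+|w|)^2$.

(c) We have $\Omega\lesssim\sqrt k\,V$. The empirical plug-in estimator has root mean square error $\lesssim kV$, for multinomial or Poisson counts.

(d) For $t\ge1$, $A(b/t)\le t^2A(b)$. Multiplying each $n_l$, or each argument of $\varphi$, by a factor in $[1/2,2]$ changes $V$ and $\Omega$ by bounded factors.

**Lemma 2.** We have $A\asymp\Omega$. For $0<b\le4\sqrt L$,
$$|\Phi-J_b\Phi|+b^{-3}|\nabla^3J_b\Phi|\lesssim A\Big(\frac L{b^2k}+s\Big).$$

Fix a smooth even $\psi$, supported in $[-1,1]^r$, whose integer translates sum to one. For $j\in\mathbb Z^r$ and $\iota\in\{0,1\}$, let $M_j^\iota$ be the Fourier multiplier with symbol $\psi(\xi-j)e^{\iota|\xi|^2/4}$. Put $w^{(j)}_l=(w_l^2+j_l^2/16)^{1/2}$.

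**Lemma 3.** For all $x$, $z$ and $j$,
$$|M_j^\iota\pi_x(z)|\le Ce^{\iota|j|^2/4-|j|^2/8+C|j|}\int\frac{\pi_x(w^{(j)})}{(1+|z-w|)^{r+10}}\,dw.$$

**Lemma 4.** Let $F\in\mathcal B_b$ be even, $b\ge1$, $z\in[0,\infty)^r$ and $X\sim\pi(z)$. Then $\mathbb E\widehat F(X)=F(z)$. If $|F(z')-F(z)|\le M(1+|z'-z|)^5$ for all $z'\in[0,\infty)^r$, then
$$\mathsf{Var}\,\widehat F(X)\lesssim M^2e^{b^2/4+Cb}.$$

**Lemma 5.** For $F=J_1\Phi$ and $X\sim\pi(z)$,
$$\mathsf{Var}\,\widehat F(X)\lesssim V^2\big(s(z)+s(z)^2\big)+A^2L^2/k^2.$$

We also use the following classical facts [DL93]. Constants are absolute.

- $\omega(g,ct)\le(1+c)\omega(g,t)$, and $E_d(g)\lesssim\omega(g,1/d)$ (Jackson).
- If $p$ has degree $d$, then $|\frac d{d\theta}p(\cos^2\theta)|\lesssim d\,\omega(p,1/d)$ (Stechkin). The $q$-th derivative in $\theta$ is at most $(2d)^q\|p\|_\infty$ (Bernstein).
- If $p$ has degree $d$ and $|p|\le1$ on $[0,1-\varepsilon]$, with $\varepsilon\le1/2$, then $|p|\le e^{Cd\sqrt\varepsilon}$ on $[0,1]$ (Chebyshev).

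Let $\Pi_j$ be the best approximant of degree $2^j$ to a normalized $g$. Put $g_0=\Pi_0$ and $g_j=\Pi_j-\Pi_{j-1}$. The definition of $N$ gives
$$g=\sum_{j=0}^{j_*}g_j+g_\infty,\qquad\|g_j\|_\infty\lesssim N(g)K^24^{-j},\qquad\|g_\infty\|_\infty\le4N(g).\tag{8}$$
For $j=0$ we used $g(0)=g(1)=0$, which implies $\|g\|_\infty\le2E_1(g)$.

## Appendix B. Minimax Lower Bounds

We prove $R\gtrsim V$ and, for small $\delta$ and $k\ge k_\delta$,
$$R\ge(1-C\delta)A-C_\delta V.\tag{9}$$
Together with Section 3.3 and Lemma 2, these prove Theorem 2. A symbol charged by only one distribution contributes zero to $D$. We call such a symbol a *dummy*.

### B.1 The two-point bound

Take $s(z)\le1$ and $|w|\le1$, and put $z^0=z/4$, $z^1=(z+w)/4$. Under hypothesis $j$, let $P_l$ put mass $s_l(z^j)\le1/4$ on symbol $1$ and the rest on its own dummy.

The two values of $D$ differ by $|\Delta_w\Phi(z)|/16$. The squared Hellinger distance between the laws of all observations is at most $2|w|^2/16\le1/8$. Le Cam's two-point inequality gives $R\gtrsim V$.

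### B.2 Reduction to a Poisson model

Let $k'=k-r$. Let $R_{\rm P}$ be the minimax risk for estimating $T=\sum_{i\le k'}\Phi(z_i)$ from independent $X_i\sim\pi(z_i)$, subject to $\sum_is_l(z_i)\le1$ for each $l$. We claim that
$$R_{\rm P}\le(1+2\delta)R+C_\delta V.\tag{10}$$

Put $y_i=z_i/\sqrt{1+2\delta}$ and $S_l=\sum_is_l(y_i)$. Split the counts into independent parts with means $\delta y_{il}^2$ and $(1+\delta)y_{il}^2$. The total of the first part, normalized and truncated, gives $\widehat S_l\in[0,1]$ with $\mathbb E(\widehat S_l-S_l)^2\le1/(\delta n_l)$.

Add to the $l$-th sample of the second part a dummy with $\mathsf{Poi}((1+\delta)n_l(1-\widehat S_l))$ artificial counts. Put $Z_l=1+S_l-\widehat S_l$; it is positive and at least $S_l$. Given the first part and the totals, we now have i.i.d. samples from distributions with masses $s_l(y_i)/Z_l$ on the original symbols.

Their divergence is $\sum_i\Phi(y_i+w_i)$, where $w_{il}=y_{il}(Z_l^{-1/2}-1)$. Since $S_l\le Z_l$,
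$$\sum_iw_{il}^2\le n_l(1-Z_l)^2\le n_l.$$
By (7) and Cauchy–Schwarz, this divergence differs from $\sum_i\Phi(y_i)=T/(1+2\delta)$ by $O(V/\sqrt\delta)$ in expectation.

If every total is at least $n_l$, apply a nearly minimax estimator to $n_l$ observations from each sample, and multiply by $1+2\delta$. Poisson tail bounds show that this condition fails with probability at most $Ce^{-c_\delta n_*}$. On that event use the plug-in estimator, whose contribution is $O_\delta(V)$ by Lemma 1(c) and Cauchy–Schwarz. This proves (10).

### B.3 A dual measure with light tails

Put $b=2(1+\delta)\sqrt L$ and $F=J_1\Phi$. Continuity and homogeneity give $\Phi-F=o(|z|^2)$ at infinity.

On the space of continuous functions that are $o(|z|^2)$, the norm $\|\cdot\|_*$ is equivalent to $\sup|e|/(1+|z|^2)$. Its dual therefore consists of signed measures with finite second moments. The distance from $\Phi-F$ to the Schwartz functions in $\mathcal B_b$ is at least $A(b)$. By the Hahn–Banach theorem, some measure $\sigma_0$ annihilates those functions and satisfies
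$$\int(\Phi-F)\,d\sigma_0\ge A(b),\qquad|\sigma_0|(\mathbb R^r)\le k,\qquad\int s_l\,d|\sigma_0|\le1.$$

Fix a nonnegative Schwartz function $\chi\in\mathcal B_1$ with integral one. If $H\in\mathcal B_{b-1}$, then $\chi(\cdot-c)H$ is a Schwartz function in $\mathcal B_b$. Integrating over $c$ shows that $\sigma_0$ annihilates $\mathcal B_{b-1}$. In particular, $\int\Phi\,d\sigma_0\ge A(b)$.

We now use homogeneity to pull in the tails. Put $t(c)^2=1+\sqrt k\,s(c)$, and define $\sigma$ by
$$\int H\,d\sigma=\iint\chi(z-c)\,t(c)^2H(z/t(c))\,dc\,d\sigma_0(z).$$
Since $t(c)\ge1$, the measure $\sigma$ also annihilates $\mathcal B_{b-1}$. Homogeneity gives
$$\int\Phi\,d\sigma\ge A(b),\qquad\int s_l\,d|\sigma|\le1.$$
Next use (1) and the inequalities $s(c)\le2s(z)+2s(z-c)$ and $s(z)/t(c)^2\le2k^{-1/2}+2s(z-c)$. They give
$$|\sigma|(\mathbb R^r)\le k+CL\sqrt k,\qquad\int s^2\,d|\sigma|\lesssim k^{-1/2}.$$

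Expand $\pi_x=\sum_jM_j^0\pi_x$, which converges in the Schwartz space. The measure $\sigma$ annihilates the terms with $|j|\le b-1-\sqrt r$. Applying Lemma 3 to the others gives, for large $k$ and all $x$,
$$\Big|\int\pi_x\,d\sigma\Big|\le k^{-(1+\delta)/2}\int\pi_x\,d\rho.\tag{11}$$
Here $\rho$ is the image of $|\sigma|$ under the random map $z\mapsto(z+w)^{(j)}$, where:

- $w$ has density proportional to $(1+|w|)^{-r-10}$;
- $j$ has probabilities proportional to $e^{-|j|^2/8+C|j|}$ on $|j|>b-1-\sqrt r$.

The prefactor in (11) bounds $e^{-b^2/8+Cb}=k^{-(1+\delta)^2/2+o(1)}$. Since $\mathbb E(|w|^4+|j|^4)\lesssim L^2$, inequality (1) gives
$$\rho(\mathbb R^r)\le2k,\qquad\int s\,d\rho\lesssim L^2,\qquad\int s^2\,d\rho\lesssim k^{-1/2}.$$

### B.4 Construction of the priors

Let $\sigma=\sigma_+-\sigma_-$ be the Jordan decomposition. Since $\sigma$ annihilates $1$ and each $s_l$, its two parts have equal masses and equal $s_l$-moments. With $\eta=k^{-\delta/2}$, define probability measures by
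$$\nu_\pm=\frac1{k'}\big(2(1-\delta)\sigma_\pm+\eta\rho\big)+\text{the remaining mass at the origin}.$$
The remaining mass is nonnegative for large $k$, and is the same for both signs.

Draw $z_1,\dots,z_{k'}$ independently from $\nu_\pm$. Each $\sum_is_l(z_i)$ has mean at most $1-\delta/2$ and variance $O(k^{-1/2})$. The constraints therefore fail with probability $O_\delta(k^{-1/2})$.

By (11), the $\chi^2$-divergence between the two laws of one count vector is at most
$$\sum_x\frac{(2\int\pi_x\,d\sigma/k')^2}{\eta\int\pi_x\,d\rho/k'}\lesssim k^{-1-\delta/2}.$$
The laws of all the counts are thus within $O(k^{-\delta/4})$ in total variation.

The prior fluctuations of $T$ may greatly exceed $A$, so we first subtract an observable statistic. Put $W=T-\sum_i\widehat F(X_i)$. Lemmas 2, 4 and 5 give
$$\mathbb E_\pm W^2\lesssim L^2(A+V)^2,\qquad \mathbb E_+W-\mathbb E_-W=2(1-\delta)\int(\Phi-F)\,d\sigma\ge2(1-\delta)A(b).$$

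Let $\widetilde T$ be any estimator, with maximum risk $R'$. Put $B=k^{\delta/8}(A+V)$, and let $Y$ be $\widetilde T-\sum_i\widehat F(X_i)$ clipped to $[-B,B]$. Separating the event on which the constraints fail,
$$\mathbb E_\pm|Y-W|\le R'+\frac{\mathbb E_\pm W^2}B+(B+\|W\|_2)\,O_\delta(k^{-1/4})=R'+o(A+V).$$
The total variation bound gives $|\mathbb E_+Y-\mathbb E_-Y|\lesssim Bk^{-\delta/4}=o(A+V)$. These error terms are uniform in $\varphi$ and the sample sizes. Hence
$$R'\ge(1-\delta)A(b)-o(A+V).$$
Since $A(b)\ge(1+\delta)^{-2}A$, this and (10) prove (9). ∎

## Appendix C. Proof of the Explicit Formulas

### C.1 Proof of Theorem 1

First let $n\ge k/L$. By Theorem 2, it suffices to show that $V\asymp\omega(g,n^{-1/2})$ and $\Omega\asymp N(g)$.

Put $h(\theta)=g(\cos^2\theta)$. In polar coordinates, $\Phi(z)=|z|^2h(\theta)/n$. Restricting to the circle $|z|^2=n$ gives $V\ge\omega(g,n^{-1/2})$. Conversely, for $2\le|z|\le\sqrt n$ and $|w|\le1$,
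$$|\Delta_w\Phi(z)|\lesssim\frac{|z|}n\|g\|_\infty+\frac{|z|^2}n\,\omega(g,C/|z|)\lesssim\omega(g,n^{-1/2}).$$
Here we used $\|g\|_\infty\lesssim\sqrt n\,\omega(g,n^{-1/2})$, which also handles $|z|<2$.

Now put $y=\sqrt L\,z$ and $H(y)=|y|^2h(\theta)$. Then
$$\Omega=\sup_{y,\ |w|\le1}\frac{|\Delta_w^3H(y)|}{K^2+|y|^2}.$$

*Upper bound on $\Omega$.* Suppose that $h=\sum_{j\le j_*}h_j+h_\infty$, where
$$|h_j^{(q)}|\lesssim\varepsilon K^22^{(q-2)j}\quad(0\le q\le3),\qquad|h_\infty|\lesssim\varepsilon.\tag{12}$$
We claim that $\Omega\lesssim\varepsilon$. The function $|y|^2h_j(\theta)$ has size $\lesssim\varepsilon K^24^{-j}|y|^2$ and third derivatives $\lesssim\varepsilon K^22^j/|y|$. Use the derivative bound when $2^j\le|y|/6$, and the size bound otherwise. Both geometric sums are $\lesssim\varepsilon K^2$. The remainder contributes $\lesssim\varepsilon(1+|y|^2)$, which proves the claim.

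By (8) and Bernstein's inequality, (12) holds with $\varepsilon=N(g)$.

*Lower bound on $\Omega$.* Lemma 2 with $b=\sqrt L$ provides an even $F\in\mathcal B_1$ such that
$$|H-F|+|\nabla^3F|\lesssim A(K^2+|y|^2).$$
On the unit disc, Taylor's theorem puts $H$ within $CAK^2$ of some $c_0+c_1y_1^2+c_2y_2^2$. Since $H$ vanishes on the axes, these coefficients are $O(AK^2)$, and so $\|h\|_\infty\lesssim AK^2$. Hence $|F(y)|\lesssim AK^2(1+|y|)^2$.

The identity $F=J_2F$ and the Paley–Wiener bound for the kernel extend this to
$$|F(y+iv)|\lesssim AK^2(1+|y|)^2e^{2|v|}.$$
Restrict $F$ to the circle of radius $d/2$, where $d\le K$. In the strip $|\mathrm{Im}\,\theta|\le1$, the restriction is $\lesssim AK^2d^2e^{1.2d}$. Truncating its Fourier series at order $2d$ therefore costs $\lesssim AK^2d^2e^{-0.8d}$. By evenness, the truncation is a polynomial of degree $d$ in $\cos^2\theta$. Thus $d^2E_d(g)\lesssim AK^2$, and $N(g)\lesssim A\asymp\Omega$.

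Finally, let $n<k/L$. Then $\varrho(g)\asymp E_1(g)$. The zero estimator has risk $\lesssim E_1(g)$. The matching lower bound follows from the case $n=\lceil k/L\rceil$, since $R$ is nonincreasing in $n$. ∎

### C.2 Proof of Corollary 2

We use that a subset of $\mathcal B_b$ with a common quadratic growth bound is precompact under local uniform convergence, with limits in $\mathcal B_b$. This follows from $F=J_{2b}F$.

**Part (a).** Put $c^2=1/m+1/n$, $b=2\sqrt L$ and $\gamma=c\sqrt k/b\to0$. Since $V\lesssim c=o(\gamma)$, it suffices to prove $A=(\beta_*+o(1))\gamma$.

Up to a sign and a quadratic polynomial, $\Phi=c_0|\ell_1\ell_2|$, where $\ell_j(z)=\langle v_j,z\rangle$ and $|v_j|\le c$:

- for total variation, $c_0=1/2$ and $\ell_{1,2}=z_1/\sqrt m\mp z_2/\sqrt n$;
- for Hellinger distance, $c_0=1$, $\ell_1=z_1/\sqrt m$ and $\ell_2=z_2/\sqrt n$.

*Upper bound.* For small $\varepsilon>0$, there is $F$ of type at most one such that $|u|-F(u)$ is bounded by $\beta_*+\varepsilon$ and tends to zero at infinity. To construct it, take a nearly optimal $F_1$ of type slightly below one. Let $F_0$ be the convolution of $|u|$ with an even Schwartz kernel of type $1/2$ and integral one; its error tends to zero. Then
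$$F(u)=F_0(u)+\Big(\frac{\sin\varepsilon'u}{\varepsilon'u}\Big)^2(F_1-F_0)(u)$$
works for small $\varepsilon'$.

Let $f_j=F(\theta\ell_j)/\theta$ with $\theta=(1-\varepsilon)b/|v_j|$. Define $f_j^0$ in the same way with $\theta=\varepsilon b/|v_j|$. Then
$$G=c_0(f_1f_2^0+f_1^0f_2-f_1^0f_2^0)\in\mathcal B_b.$$
With $e_j=|\ell_j|-f_j$,
$$\Phi-G=c_0(e_1|\ell_2|+e_2|\ell_1|)+O_\varepsilon(c^2/b^2).$$
We have $|e_j|\le(\beta_*+C\varepsilon)|v_j|/b$ everywhere, and $|e_j|\le\varepsilon c/b$ unless $|\ell_j|\le C_\varepsilon c/b$. If both $|\ell_j|$ are this small, the whole error is $O_\varepsilon(c^2/b^2)$. Therefore
$$|\Phi-G|\le\frac{\beta_*}b\sqrt{c_1s_1+c_2s_2}+\frac{C\varepsilon c}b\sqrt s+O_\varepsilon(c^2/b^2).$$
Here $(c_1,c_2)=(c^2/2,c^2/2)$ for total variation and $(1/n,1/m)$ for Hellinger distance. The arithmetic–geometric mean inequality gives $\|\sqrt{c_1s_1+c_2s_2}\|_*\le\sqrt{k(c_1+c_2)}=c\sqrt k$. Hence $A\le(\beta_*+C\varepsilon)\gamma+O_\varepsilon(\gamma^2)$.

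*Lower bound.* Suppose $G\in\mathcal B_b$ and $|\Phi-G|\le W:=a_0/k+a_1s_1+a_2s_2$, with $a=a_0+a_1+a_2=O(\gamma)$. Assume $|v_1|\asymp c$. Take $z^0$ with $\ell_1(z^0)=0$ and $s(z^0)\asymp1/k$, and put
$$\mu=c_0|v_1||\ell_2(z^0)|/b\asymp\gamma/k.$$
On the line $z^0+uv_1/(b|v_1|)$, we have $\Phi/\mu\to|u|$ and $(W-W(z^0))/\mu\to0$ locally uniformly. On the same line, $G/\mu$ has type at most one and is $O(1+u^2)$. Compactness and the definition of $\beta_*$ give
$$W(z^0)\ge(\beta_*-o(1))\mu.$$

For total variation, choose $s_1(z^0)=s_2(z^0)=1/k$. This gives $a\ge(\beta_*-o(1))\gamma$.

For Hellinger distance, put $\zeta=n/(m+n)$ and choose $s_2(z^0)=1/(\zeta k)$. This gives $\zeta a_0+a_2\ge(\zeta\beta_*-o(1))\gamma$. Along subsequences with $\zeta\to0$, the inequality holds trivially. By symmetry, $(1-\zeta)a_0+a_1\ge((1-\zeta)\beta_*-o(1))\gamma$. Adding the two inequalities completes part (a).

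**Part (b).** In the coordinates of Appendix C.1,
$$K^2A=\inf\{\alpha+K^2(\alpha_1+\alpha_2):\ |H-F|\le\alpha+\alpha_1y_1^2+\alpha_2y_2^2,\ F\in\mathcal B_2\}\le C_f.$$
Since $A\asymp N(g)$, this quantity is bounded above and bounded away from zero. As $K\to\infty$, nearly optimal choices have $\alpha_1,\alpha_2\to0$. Compactness then gives $K^2A\to C_f$.

Bernstein's inequality and $\sum_j2^jE_{2^j}(g)<\infty$ show that $h$ is Lipschitz. Thus $V\lesssim_f n^{-1/2}=o(K^{-2})$, and Theorem 2 applies. ∎

### C.3 Proof of Theorem 4

**Lower bound.** For arbitrary $P,Q'$, put $Q=P/U+(1-1/U)Q'$. Then $p_i\le Uq_i$. From $2n$ samples of $P$ and $n$ samples of $Q'$, we can generate $n$ independent samples from each of $P$ and $Q$.

Put $\tilde p_i=(1+1/U)p_i$ and $\tilde q_i=(1-1/U)q_i'$. Up to a known constant,
$$D_f(P\|Q)=\sum_i(\tilde p_i+\tilde q_i)\,g_U\Big(\frac{\tilde p_i}{\tilde p_i+\tilde q_i}\Big).$$
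Theorem 2, Lemma 1(d) and Appendix C.1 give $R_U\gtrsim\varrho(g_U)$.

**Upper bound.** Put $x_*=2U/(2U+1)$, and normalize $g$ to vanish at $0$ and $x_*$. Let $\Pi_j$ be its best approximant of degree $2^j$ on $[0,x_*]$, and choose $I$ with $2^I\le\sqrt U<2^{I+1}$.

Take a smooth cutoff $\chi$ equal to one on $[0,U/(U+1)]$ and supported in $\{1-x\ge\frac43(1-x_*)\}$. It can be chosen so that $\chi(\cos^2\theta)$ has $q$-th derivative $O(U^{q/2})$ for $q\le3$. Define
$$\tilde g=\Pi_I+\chi\cdot(g-\Pi_I)\quad\text{on }[0,1].$$
Then $D_{\tilde g}=D_g$ on the constrained class. It suffices to bound $\Omega$ and $V$ for the normalization of $\tilde g$.

We use two facts. By Chebyshev's inequality, a polynomial of degree $O(\sqrt U)$ has comparable suprema on the support of $\chi$ and on $[0,1]$. Also, write $x=\cos^2\theta=x_*\cos^2\vartheta$. On the support of $\chi$,
$$\frac{d\vartheta}{d\theta}=\frac{\sin\theta}{\sqrt{\sin^2\theta-(1-x_*)}},\qquad\text{so}\qquad\frac{d^q\vartheta}{d\theta^q}=O(U^{(q-1)/2})\quad(1\le q\le3).$$

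To bound $\Omega$, use the following pieces:

- $\Pi_0$ minus the affine normalization of $\tilde g$, which has size $\lesssim E_1(g_{2U})$;
- $\Pi_j-\Pi_{j-1}$ for $1\le j\le\min(I,j_*)$;
- $\chi\cdot(\Pi_j-\Pi_{j-1})$ for $I<j\le j_*$.

The remainder is $\chi\cdot(g-\Pi_{j_*})$ if $j_*\ge I$, and $\Pi_I-\Pi_{j_*}+\chi\cdot(g-\Pi_I)$ otherwise. The two facts and Bernstein's inequality verify (12) with $\varepsilon=N(g_{2U})$. Hence $\Omega\lesssim N(g_{2U})$.

To bound $V$, put $\omega_0=\omega(g_{2U},n^{-1/2})$. Since $U\le n$, the Jackson and Stechkin inequalities give
$$|g-\Pi_I|\lesssim\sqrt{n/U}\,\omega_0,\qquad|d\Pi_I/d\vartheta|\lesssim\sqrt n\,\omega_0\qquad\text{on }[0,x_*].$$
Now $(d\Pi_I/d\theta)^2=4x(1-x)\Pi_I'(x)^2$ is a polynomial in $x$ of degree $O(\sqrt U)$. It is $\lesssim n\omega_0^2$ on the support of $\chi$, and hence on $[0,1]$. The product rule for differences gives $\omega(\tilde g,n^{-1/2})\lesssim\omega_0$. The affine normalization has size $\lesssim\sqrt n\,\omega_0$, so it obeys the same bound. Theorem 2 completes the proof. ∎

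For the KL example, $g(x)=x\log x-x\log(1-x)$. Standard estimates give $E_d(g_U)\lesssim U/d^2$ and $\omega(g_U,t)\lesssim\sqrt U\,t$. Conversely, the best degree-$d$ approximation error of $\log x$ on $[c/d^2,1]$ is bounded below by a constant [WY16, Lemma 5]. Hence $E_d(g_U)\gtrsim1$ for some $d\asymp\sqrt U$ with $d\le\sqrt U$. Together with Jackson's inequality, this gives the matching lower bounds.

## Appendix D. Proof of Auxiliary Lemmas

### D.1 Proof of Lemma 1

The segment from $z/(2\tau)$ to $(z+w)/(2\tau)$ lies in $\{s\le1\}$. It splits into at most $1+|w|/(2\tau)$ steps of length at most one. Homogeneity gives (a). Integrating (a) against the kernel and using (1) gives (b).

For (c), apply (a) to the first differences that make up $\Delta_w^3\Phi$. For the plug-in estimator, apply (a) with $w=\sqrt{X_i}-z_i$, which has bounded fourth moments.

For (d), the function $G^t$ has spectrum in the ball of radius $b/t$, and $\|\Phi-G^t\|_*\le t^2\|\Phi-G\|_*$. In the variables $\sqrt{p_l}$, the steps defining $V$ and $\Omega$ range over ellipsoids that shrink as the $n_l$ increase. The identity $\Delta_w^q\Phi(z)=t^2\Delta_{w/t}^q\Phi(z/t)$ bounds the effect of enlarging these ellipsoids, or the domain, by a bounded factor. ∎

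### D.2 Proof of Lemma 2

Take $G\in\mathcal B_{2\sqrt L}$ nearly attaining $A$, and put $t=4\sqrt L/b$. Then $G^t\in\mathcal B_{b/2}$, so
$$\Phi-J_b\Phi=(\mathrm{Id}-J_b)(\Phi-G^t).$$
We have $|\Phi-G^t|\lesssim A(t^2/k+s)$. By (1), convolution at scale $1/b$ adds at most $CAL/(b^2k)$ to this bound. This proves the bound on $\Phi-J_b\Phi$.

For $\beta=b2^{-j}$, the function $(J_\beta-J_{\beta/2})\Phi$ is fixed by $J_{2\beta}$. Differentiating that kernel bounds its third derivatives by
$$CA\beta^3\big(L/(\beta^2k)+s\big).$$
Sum over $j\ge0$. The remainder vanishes because $\nabla^3J_\beta\Phi(z)=O_{\varphi,z}(\beta)$ as $\beta\to0$. This proves the derivative bound.

Taking $b=\sqrt L$ and writing $\Phi=(\Phi-J_b\Phi)+J_b\Phi$ gives $\Omega\lesssim A$. For the converse, define
$$G(z)=\Phi(z)+\int\Delta_w^3\Phi(z)\,b^r\kappa(bw)\,dw.$$
The unshifted term $\Phi(z)$ cancels, so $G\in\mathcal B_b$. With $t=\max(1,b|w|)$, homogeneity gives $|\Delta_w^3\Phi(z)|\le\Omega(t^2/k+s(z))$. Integrating yields $A\lesssim\Omega$. ∎

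### D.3 Proof of Lemma 3

The kernel of $M_j^\iota$ is $e^{\iota|j|^2/4}e^{i\langle j,w\rangle}\kappa_j(w)$, where $\kappa_j$ has Fourier transform $\psi(\xi)e^{\iota(\langle j,\xi\rangle/2+|\xi|^2/4)}$. Integration by parts gives
$$|\kappa_j(w+iv)|\le Ce^{C(|j|+|v|)}(1+|w|)^{-r-10}.$$

The likelihood is entire and decays rapidly in horizontal strips. In the convolution integral we may therefore replace $w$ by $w-ij/4$. The oscillating factor then has modulus $e^{-|j|^2/4}$. Moreover,
$$\big|e^{-(u+iv)^2}(u+iv)^{2x}\big|=e^{2v^2}\,e^{-(u^2+v^2)}(u^2+v^2)^x,$$
so $|\pi_x(w-ij/4)|=e^{|j|^2/8}\pi_x(w^{(j)})$. Multiplying these bounds proves the lemma. ∎

### D.4 Proof of Lemma 4

The duplication formula for the gamma function gives
$$\sum_x\pi_x(z)c_x\pi_x(w)=\prod_l\frac{e^{-z_l^2-w_l^2}\cosh(2z_lw_l)}{\sqrt\pi}.$$
This is the density of $\mathcal N(z,I/2)$ with independent random signs attached to the coordinates. Since $F^\sharp$ is even, and Gaussian convolution multiplies Fourier transforms by $e^{-|\xi|^2/4}$, the estimator is unbiased.

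The estimator reproduces constants, so we may assume $F(z)=0$. Insert $F^\sharp=\sum_{|j|\le b+\sqrt r}M_j^1F$ into (2). The transpose of $M_j^1$ is $M_{-j}^1$, so Lemma 3 gives
$$|\widehat F(x)|\lesssim e^{b^2/8+Cb}\max_{|j|\le b+\sqrt r}\iint\frac{|F(z')|\,c_x\pi_x(w^{(j)})}{(1+|z'-w|)^{r+10}}\,dw\,dz'.$$

For $u\ge0$, the function $2x\log u-u^2$ has its maximum at $\sqrt x$ and second derivative at most $-2$. With Stirling's formula, this gives
$$c_x\pi_x(w^{(j)})\lesssim e^{-|w^{(j)}-\sqrt x|^2}.$$
Each $w_l^{(j)}$ is within $|j_l|/4$ of $|w_l|$. By evenness and the hypothesis on $F$, the double integral is therefore
$$\lesssim M(1+|j|)^{r+5}(1+|\sqrt x-z|)^5.$$
Finally, the Poisson Chernoff bound gives $\mathbb P(|\sqrt{X_l}-z_l|>u)\le2e^{-u^2}$. Squaring and taking expectations proves the variance bound. ∎

### D.5 Proof of Lemma 5

By evenness, assume $z\in[0,\infty)^r$, and write $s=s(z)$. If $s\ge1/n_*$, apply Lemma 1(b) with $\beta=1$, followed by Lemma 4.

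Suppose $s<1/n_*$, and put $\epsilon_0=AL/k$. By Lemma 2 and (1),
$$|F-\Phi|(z')+|\nabla^3F(z')|\lesssim\epsilon_0(1+|z'-z|)^2.$$
Let $S=\{l:z_l<1\}$, and let a bar denote setting the coordinates in $S$ to zero. Evenness and Taylor's theorem give
$$F(z')=F(\bar z')+\sum_{l\in S}c_lz_l'^{\,2}+O\big(\epsilon_0(1+|z'-z|)^5\big),\qquad c_l=\tfrac12\partial_l^2F(\bar z).$$

For $l\notin S$ we have $1/n_l\le s$, so (7) gives
$$|\Phi(\bar z')-\Phi(\bar z)|\lesssim V\sqrt s\,(1+|z'-z|)^2.$$
Thus $F(z')-\sum_{l\in S}c_lz_l'^{\,2}$ satisfies the hypothesis of Lemma 4 with $M\lesssim V\sqrt s+\epsilon_0$.

The estimator (2) of the subtracted polynomial is $\sum_{l\in S}c_lX_l$. Evaluate the Taylor formula at $\bar z$ plus the $l$-th unit vector and use (7). This gives $|c_l|\lesssim V\sqrt{s+1/n_l}+\epsilon_0$. Consequently,
$$\mathsf{Var}\sum_{l\in S}c_lX_l=\sum_{l\in S}c_l^2z_l^2\lesssim V^2s+\epsilon_0^2.$$
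Combining the two parts proves the lemma. ∎
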